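\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\dd}{\partial}
\newcommand{\db}{\bar{\partial}}
\newcommand{\n}{\nabla}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\DD}{\mathbb{D}}

\title[Uniqueness and Global Stability]{Uniqueness and Global Stability of Bismut Einstein Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Bismut Ricci flat pluriclosed metric on a compact complex manifold is unique in its Aeppli class up to automorphisms, and that pluriclosed flow from any metric in this class converges exponentially to a Bismut Ricci flat metric.
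Steady solitons are unique in the same sense, and attract the flow up to automorphisms.
The proof rests on a Bochner formula for the linearized flow, which shows that the curvature scale depends on the initial metric in a Lipschitz way, uniformly in time.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $(M,J)$ be a compact connected complex manifold of complex dimension $n$.
The pluriclosed flow of Streets and Tian \cite{ST10} deforms a pluriclosed metric by
\begin{align*}
\dd_t\omega=-\rho^{1,1}(\omega),
\end{align*}
where $\rho$ is the Bismut Ricci form.
Its fixed points up to scaling are the Bismut Einstein metrics, that is, the pluriclosed solutions of $\rho^{1,1}=\lambda\omega$.
Ye \cite{Ye} proved that they are K\"ahler Einstein if $\lambda\neq0$, and Bismut Ricci flat if $\lambda=0$.
So all non-K\"ahler examples are Bismut Ricci flat.
These metrics, also called Bismut Hermitian Einstein, are the pluriclosed counterpart of Calabi-Yau metrics.
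They are the simplest steady solitons.

\begin{definition}
A pluriclosed metric $\hat\omega$ is a steady soliton if $\rho^{1,1}(\hat\omega)=\Lie_Z\hat\omega$ for a real holomorphic vector field $Z$.
It generates the solution $\Theta_t^*\hat\omega$, where $\Theta_t$ is the flow of $-Z$.
\end{definition}

A Ricci flat K\"ahler metric is unique in its K\"ahler class \cite{Cal}, and attracts every K\"ahler-Ricci flow in that class \cite{Cao}.
For pluriclosed metrics the K\"ahler class is replaced by the Aeppli class.

\begin{question}\label{ques}
Is a Bismut Ricci flat metric, or a steady soliton, determined by its Aeppli class up to automorphisms?
Does pluriclosed flow find it from every initial metric in the class?
\end{question}

Garcia-Fernandez, Jordan and Streets \cite{GJS} proved convergence on Bismut flat backgrounds (see also \cite{Bar}), and Streets \cite{St26} recently proved it on K\"ahler manifolds with $c_1=0$.
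Local stability was studied by Lee \cite{Lee}.
Steady solitons on Hopf surfaces were constructed in \cite{St19}; their uniqueness among generalized K\"ahler solitons is proved in \cite{ASU}, and \cite{ZZ} is a recent study of the surface case.
The global results use a K\"ahler or flat background, or a reduction to a scalar equation.
They do not apply to a general Bismut Ricci flat metric, and non-K\"ahler examples which are not Bismut flat are now known \cite{ALL,PR}.

We answer Question \ref{ques} in every dimension, with no further assumption.
Write $\Aut^0(M)$ for the identity component of the group of biholomorphisms.

\begin{theorem}\label{thm-main}
Let $\hat\omega$ be a steady soliton on $M$, and let $\omega$ be any pluriclosed metric in the Aeppli class of $\hat\omega$.

(a) The pluriclosed flow $\omega(t)$ starting at $\omega$ exists for all $t\geq0$.
The family $(\Theta_t^{-1})^*\omega(t)$ is precompact in $C^\infty$, and each of its limit points as $t\to\infty$ is $\Phi^*\hat\omega$ for some $\Phi\in\Aut^0(M)$.

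(b) If $\omega$ is also a steady soliton, then $\omega=\Phi^*\hat\omega$ for some $\Phi\in\Aut^0(M)$.

(c) If $\hat\omega$ is Bismut Ricci flat, then there is $\Phi\in\Aut^0(M)$ such that $\omega(t)\to\Phi^*\hat\omega$ exponentially in every $C^m$ norm.
\end{theorem}

This completes the uniqueness theory of Bismut Einstein metrics.

\begin{corollary}\label{cor-main}
(a) Two Bismut Einstein metrics with the same Einstein constant and the same Aeppli class differ by an element of $\Aut^0(M)$.

(b) Let $\hat\omega$ be Bismut Ricci flat.
Every compact group of biholomorphisms preserving its Aeppli class is conjugate, by an element of $\Aut^0(M)$, to a group of isometries of $\hat\omega$.
\end{corollary}

Theorem \ref{thm-main} comes from a more general fact: two solutions starting in the same Aeppli class have the same behavior at infinity, as soon as one of them has controlled geometry.
With $\n$, $\Omega$ and $T$ denoting the Chern connection, curvature and torsion, put
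\begin{align*}
N(\omega)=\max_M\big(|\Omega|^2+|\n T|^2+|T|^4\big)^{1/2}.
\end{align*}

\begin{theorem}\label{thm-class}
Let $\omega_0(t)$ be a solution of pluriclosed flow defined for all $t\geq0$.
Let $\omega_1(t)$ be a solution with $\omega_1(0)$ in the Aeppli class of $\omega_0(0)$.
Then $\omega_1(t)$ exists for all $t\geq 0$, and the following hold.

(a) If $tN(\omega_0(t))$ is bounded, then so is $tN(\omega_1(t))$.
Moreover, for $t\geq1$ and every $m$,
\begin{align*}
|\n^m(g_1(t)-g_0(t))|\leq C_m t^{-(m+1)/2},
\end{align*}
where the norm and the connection are those of $g_0(t)$.

(b) If $N(\omega_0(t))$ and the diameter of $\omega_0(t)$ are bounded, then the same is true for $\omega_1(t)$.
Moreover, there are diffeomorphisms $\Psi_t$ such that $\Psi_t^*g_1(t)-g_0(t)$ and $\Psi_t^*J-J$ tend to zero in $C^m(g_0(t))$ for every $m$.
\end{theorem}

Collapsing is allowed in both parts, and in (b) the complex structure may jump in the limit.
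For K\"ahler-Ricci flow, the independence of the singularity type from the initial metric is studied in \cite{WZ}.
We do not address which Aeppli classes contain a soliton.

To prove these theorems we join the two initial metrics by a segment, as Tian and Zhu \cite{TZ} did on Fano manifolds.
The variation of the flow along the segment is described by a $(1,0)$-form $\xi$.
Our main observation is that $|\xi|^2$ is a subsolution of the heat equation.
A formula of the same shape, for a different equation on a K\"ahler background, appears in \cite{St26}.
Since $|\xi|$ scales like a length, its bound controls the change of the curvature scale $N^{-1/2}$ along the segment.
In the equality case the variation is the Lie derivative along a holomorphic vector field, and this restores the curvature bound after each step.

We also need every flow along the segment to exist for all time.
On K\"ahler manifolds this follows from \cite{St26}.
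We include a proof which covers our situation, by a maximum principle on holomorphic discs.
It uses holomorphic frames which are unitary on the boundary, the resulting formula for the Hessian of area, and comparison with dilated discs.
For a fixed K\"ahler metric these tools are developed in \cite{DGX,OAI}, and a Hermitian area Hessian appears in \cite{QT}.

The paper is organized as follows.
Section \ref{sec-pre} fixes notation and quotes two regularity theorems.
Section \ref{sec-Bochner} contains the Bochner formula, and Section \ref{sec-exist} the long time existence.
We prove Theorem \ref{thm-class} in Section \ref{sec-class} and Theorem \ref{thm-main} in Section \ref{sec-soliton}.
The proofs of three computational lemmas are left to the appendix.

\section{Preliminary}\label{sec-pre}

\subsection{Chern connection and pluriclosed flow}
We identify a Hermitian tensor $g$ with the form $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$.
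The $(1,0)$ and $(0,1)$ parts of $\n$ are written $\n'$ and $\n''$.
Set
\begin{gather*}
T_{ij\bar k}=\dd_ig_{j\bar k}-\dd_jg_{i\bar k},\qquad
\tau_k=g^{\bar ji}T_{ik\bar j},\qquad
S_{i\bar j}=g^{\bar qp}\Omega_{p\bar qi\bar j},\\
Q_{i\bar j}=g^{\bar qp}g^{\bar ts}T_{is\bar q}\overline{T_{jt\bar p}},\qquad
\Delta=g^{\bar qp}\n_p\n_{\bar q},\qquad \Box=\dd_t-\Delta .
\end{gather*}
To a $(1,0)$-form $\xi$ we attach a Hermitian tensor and two vector fields,
\begin{align*}
(D\xi)_{k\bar l}=\dd_{\bar l}\xi_k+\dd_k\overline{\xi_l},\qquad
X^k=g^{\bar lk}\overline{\xi_l},\qquad Y=\tfrac12(X+\overline X).
\end{align*}
For pluriclosed metrics the flow has two equivalent forms \cite{ST10}:
\begin{align}\label{eq-flow}
\dd_tg_{k\bar l}=\dd_k\dd_{\bar l}\log\det g+(D\tau)_{k\bar l}=-S_{k\bar l}+Q_{k\bar l}.
\end{align}
The second form is strictly parabolic, so solutions are unique and depend smoothly on the initial metric.
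We will use the Bochner formula of \cite[Section 4]{Ye} for $(1,0)$-forms:
\begin{align}\label{eq-Ye}
\Delta|\xi|^2=2\re(\Delta\xi,\xi)+|\n'\xi|^2+|\n''\xi|^2+S(X,\overline X).
\end{align}

\subsection{Aeppli classes}
Two real pluriclosed $(1,1)$-forms lie in the same Aeppli class if they differ by some $D\xi$.
By Hodge theory \cite{Sch}, the space of classes is finite dimensional, and the forms $D\xi$ are exactly the real pluriclosed forms orthogonal to a finite dimensional space of smooth forms.
In particular each class is closed.

By \eqref{eq-flow} and Stokes' theorem, a holomorphic map $f:\mathbb P^1\to M$ satisfies
\begin{align}\label{eq-curve}
\frac1{2\pi}\int f^*\omega(t)=\frac1{2\pi}\int f^*\omega(0)+t\deg f^*K_M .
\end{align}

\subsection{Two regularity theorems}
\begin{theorem}[{\cite[Section 7]{ST11}}]\label{thm-Shi}
If a solution satisfies $N\leq4r^{-2}$ on $[t-r^2/4,t]$, then
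$|\n^m\Omega|+|\n^{m+1}T|\leq C(n,m)r^{-2-m}$ on $[t-r^2/8,t]$.
\end{theorem}

Under such bounds, the $C^m$ norms defined by the Chern and Levi-Civita connections are equivalent.
Also, after rescaling to $r=1$ and pulling back by an exponential map to a ball of fixed radius, $\Box$ is uniformly parabolic with uniformly smooth coefficients.
This needs no bound on the injectivity radius.

\begin{theorem}[{\cite{JS}, \cite[Section 5]{GJS}}]\label{thm-G}
Let $g(t)$ solve pluriclosed flow on $[0,t_\infty)$, $t_\infty<\infty$.
There are Hermitian metrics $G(t)$ of constant determinant on a fixed holomorphic vector bundle over $M$ such that $G^{-1}\dd_tG=-\tr_gF_G$, where $F_G$ is the Chern curvature.
If $G(t)$ is uniformly equivalent to $G(0)$, then the flow extends beyond $t_\infty$.
\end{theorem}

The usual Schwarz lemma for this equation (see \cite[Section 3]{JS}) gives
\begin{align}\label{eq-Schwarz}
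\Box\log\tr_GG(0)\leq C\tr_gg(0).
\end{align}

\section{A Bochner Formula for the Linearized Flow}\label{sec-Bochner}
Throughout this section $g(t)$ is a solution of pluriclosed flow, and $\xi(t)$ is a $(1,0)$-form solving the linear parabolic system which in a unitary frame reads
\begin{align}\label{eq-xi}
\dd_t\xi_k=\Delta\xi_k-\sum_{i,j}T_{ik\bar j}\,\overline{\n_{\bar j}\xi_i}.
\end{align}

\begin{lemma}\label{lem-lin}
The tensor $D\xi$ solves the linearization of $\dd_tg=-S+Q$ along $g(t)$.
\end{lemma}

The calculation is in the appendix.

\subsection{Bochner formula}
Put
\begin{align*}
U_{i\bar j}=\n_{\bar j}\xi_i+T_{ik\bar j}X^k,\qquad e(\xi)=|\n'\xi|^2+|U|^2 .
\end{align*}

\begin{theorem}\label{thm-Bochner}
We have $\Box|\xi|^2=-e(\xi)$.
In particular $\max_M|\xi|$ is non-increasing.
\end{theorem}
\begin{proof}
By \eqref{eq-flow}, $\dd_t|\xi|^2=2\re(\dd_t\xi,\xi)+(S-Q)(X,\overline X)$.
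Subtracting \eqref{eq-Ye} and using \eqref{eq-xi}, we get in a unitary frame
\begin{align*}
\Box|\xi|^2=-|\n'\xi|^2-|\n''\xi|^2-2\re\sum_{i,j}T_{ik\bar j}X^k\,\overline{\n_{\bar j}\xi_i}-Q(X,\overline X).
\end{align*}
Since $Q(X,\overline X)=\sum_{i,j}|T_{ik\bar j}X^k|^2$, the last three terms add up to $-|U|^2$.
\end{proof}

The next lemma explains the meaning of $e(\xi)$.

\begin{lemma}\label{lem-Lie}
In a unitary frame, the tensors $\Lie_YJ$ and $D\xi-\Lie_Yg$ are linear combinations of $\n'\xi$, $U$ and their conjugates, with constant coefficients.
So if $e(\xi)=0$, then $Y$ is real holomorphic and $D\xi=\Lie_Yg$.
\end{lemma}
\begin{proof}
We have $g_{k\bar l}\dd_{\bar j}X^k=\overline{\n_j\xi_l}$.
This tensor determines $\Lie_YJ$ and the $(2,0)$ and $(0,2)$ parts of $\Lie_Yg$.
For the $(1,1)$-part,
\begin{align*}
(\Lie_Xg)_{i\bar j}=X^k\dd_kg_{i\bar j}+g_{k\bar j}\dd_iX^k
=\dd_i\overline{\xi_j}-T_{ik\bar j}X^k=(D\xi)_{i\bar j}-U_{i\bar j}.
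\end{align*}
It remains to take the Hermitian part.
\end{proof}

\subsection{Some estimates}
\begin{lemma}\label{lem-der}
If $N\leq4r^{-2}$ and $|\xi|\leq\ell$ on $[t-r^2/4,t]$, then at time $t$
\begin{align*}
|\n^m\xi|\leq C(n,m)\,\ell r^{-m},\qquad |\n^mD\xi|\leq C(n,m)\,\ell r^{-m-1}.
\end{align*}
\end{lemma}
\begin{proof}
Equation \eqref{eq-xi} is linear and invariant under parabolic rescaling, so we may take $r=\ell=1$.
By Theorem \ref{thm-Shi} its coefficients are uniformly smooth in exponential charts, and the interior parabolic estimates apply.
\end{proof}

\begin{prop}\label{prop-decay}
Suppose $g(t)$ exists for all $t\geq0$, with bounded $N$ and bounded diameter.
Then $\n'\xi$, $U$ and all their covariant derivatives tend to zero uniformly as $t\to\infty$.
\end{prop}
\begin{proof}
All derivatives are bounded by Lemma \ref{lem-der}.
So by interpolation it suffices to show that $\max_Me(\xi)\to0$.
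Suppose instead that $e(\xi)(x_j,t_j)\geq\delta>0$ with $t_j\to\infty$.
Then $e(\xi)\geq\delta/2$ on a parabolic cylinder of fixed size centered at $(x_j,t_j)$.

Let $\mu(t)=\max_M|\xi|^2$.
For $t\geq t_j-1$ the function $w_j=\mu(t_j-1)-|\xi|^2$ is non-negative, and $\Box w_j=e(\xi)\geq0$.
Comparison with a bump function gives a uniform positive lower bound for $w_j$ on a smaller cylinder.
Any point of $M$ is joined to $x_j$ by a chain of exponential charts whose number is bounded independently of $j$.
The weak Harnack inequality along this chain gives $w_j(\cdot,t_j+1)\geq c>0$, with $c$ independent of $j$.
Thus $\mu(t_j+1)\leq\mu(t_j-1)-c$.
This is impossible, since $\mu$ is non-increasing and non-negative.
\end{proof}

\section{Long Time Existence}\label{sec-exist}
This section supplies the existence statement that we need.

\begin{prop}\label{prop-exist}
Suppose $\deg f^*K_M\geq0$ for every holomorphic map $f:\mathbb P^1\to M$.
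Then every solution of pluriclosed flow on $M$ exists for all $t\geq0$.
\end{prop}

Let $g(t)$ be a solution on $[0,t_\infty)$ with $t_\infty<\infty$.
We will show that it extends.
The subscript $0$ refers to $g(0)$.
By Lelong's inequality, the $g(0)$-areas of compact curves have a positive lower bound.
So by \eqref{eq-curve} there is $a>0$ such that
\begin{align}\label{eq-gap}
\frac1{2\pi}\int f^*\omega(t)>a\quad\text{for all non-constant }f:\mathbb P^1\to M\text{ and all }t<t_\infty .
\end{align}

\subsection{Holomorphic discs}
Let $\mathcal D$ be the space of holomorphic maps $f$ from the unit disc $\DD$ to $M$ of Sobolev class $W^{1,4}$.
They are continuous on $\overline\DD$.
By \cite[Theorem 1.1]{For}, $\mathcal D$ is a complex Banach manifold, whose tangent space at $f$ consists of the holomorphic sections of $f^*T^{1,0}M$ of class $W^{1,4}$.
Using Lebesgue measure on $\DD$, define
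\begin{align*}
A(f,t)=\frac1\pi\int_\DD|f'|^2_{g(t)},\qquad B(f)=\int_\DD|f'|_0^4 .
\end{align*}
Thus $A$ is the area, normalized as in \eqref{eq-gap}.
The next two lemmas are proved in the appendix.

\begin{lemma}\label{lem-frame}
Fix $t_1<t_\infty$.
There is $C=C(t_1)$ such that the following hold whenever $f\in\mathcal D$, $t\leq t_1$ and $A(f,t)\leq a$.

(a) $(1-|z|)|f'(z)|_0\leq C$ on $\DD$.

(b) There is a holomorphic frame $v_1,\dots,v_n$ of $f^*T^{1,0}M$ of class $W^{1,4}$, whose Gram matrix $H$ with respect to $g(t)$ satisfies
\begin{align*}
H=I\ \text{ on }\dd\DD,\qquad C^{-1}I\leq H\leq CI,\qquad \int_\DD|\n v_i|^4\leq CB(f).
\end{align*}
\end{lemma}

Given such $(f,t)$, choose a holomorphic map $y\mapsto F(\cdot,y)\in\mathcal D$, defined near $0\in\mathbb C^n$, with $F(\cdot,0)=f$ and $\dd_{y_i}F(\cdot,0)=v_i$.
Let $e_1,\dots,e_n$ be the standard basis of $\mathbb C^n$.
For $k\in\{1,2\}$ the \emph{variations of order $k$} are
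\begin{align*}
f_{i,\sigma}(z)=F(z,\sigma z^ke_i),\qquad i=1,\dots,n,
\end{align*}
for small $\sigma\in\mathbb C$.
They fix the $(k-1)$-jet of $f$ at $0$.
For a function $E$ on $\mathcal D$ put
\begin{align*}
\Delta_kE=\sum_i\dd_\sigma\dd_{\bar\sigma}E(f_{i,\sigma})\big|_{\sigma=0}.
\end{align*}

\begin{lemma}\label{lem-area}
In the situation of Lemma \ref{lem-frame},
\begin{align*}
(\dd_t-\Delta_k)A=-nk,\qquad \Delta_kB\leq C(t_1)(1+B).
\end{align*}
\end{lemma}

\subsection{A maximum principle}
\begin{lemma}\label{lem-max}
Let $\mathcal S\subset\mathcal D$ be closed under uniform convergence, and let $t'<t_1<t_\infty$.
Let $E=A+E'$ on $\mathcal S\times[t',t_1]$, where $E'$ is bounded, continuous for uniform convergence of discs, differentiable in $t$, and smooth along holomorphic families.
Assume that $E\geq0$ at time $t'$, and that $A\leq a$ wherever $E<0$.
If $E$ is negative somewhere, then there is a pair $(f,t)$ such that

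(i) $E(f,t)<0$, and $f$ minimizes $E(\cdot,t)+\delta B$ on $\mathcal S$ for some $\delta>0$;

(ii) if the variations of order $k$ of $f$ stay in $\mathcal S$, then $(\dd_t-\Delta_k)E<0$ at $(f,t)$.
\end{lemma}
\begin{proof}
Take $K$ larger than the constant in Lemma \ref{lem-area}.
For small $\epsilon>0$ the function $E_\epsilon=E+\epsilon e^{Kt}(1+B)$ is negative somewhere.
On $\{E_\epsilon\leq0\}$ the function $B$ is bounded.
So every sequence in this set has a subsequence whose discs converge uniformly on $\overline\DD$, and smoothly in the interior.
By Fatou's lemma the limit lies in the set again.

Hence there is a first time $t>t'$ at which $E_\epsilon(f,t)\leq0$ for some $f$.
Then $E_\epsilon(f,t)=0$ is the minimum of $E_\epsilon(\cdot,t)$, which gives (i).
In the situation of (ii) we have $\dd_tE_\epsilon\leq0\leq\Delta_kE_\epsilon$, and therefore
\begin{align*}
(\dd_t-\Delta_k)E\leq-\epsilon e^{Kt}\big(K(1+B)-\Delta_kB\big)<0. \tag*{\qedhere}
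\end{align*}
\end{proof}

The constant $K$ depends on $t_1$, but it does not enter any estimate below.
So these estimates hold up to time $t_\infty$.

\subsection{Proof of Proposition \ref{prop-exist}}
Fix $t_0<t_\infty$ with $2n(t_\infty-t_0)\leq a/2$.
All constants below are independent of $t\in[t_0,t_\infty)$.

\medskip
{\bf Step 1. Large discs keep their area.}
By Lemma \ref{lem-frame}(a), there is $R$ such that $|f'(0)|_0\geq R$ implies $A(f,t_0)>a$.
Consider $E=A-a+2n(t-t_0)$ on $\mathcal S=\{|f'(0)|_0\geq R\}$.
Variations of order $2$ stay in $\mathcal S$, and $(\dd_t-\Delta_2)E=0$.
By Lemma \ref{lem-max}, $E\geq0$.
Thus
\begin{align}\label{eq-large}
A(f,t)\geq a/2\qquad\text{if }|f'(0)|_0\geq R .
\end{align}

\medskip
{\bf Step 2. Small discs.}
We claim that, for some $c>0$,
\begin{align}\label{eq-small}
A(f,t)\geq c\min(|f'(0)|_0,R)^{2n}\qquad\text{for all }f\in\mathcal D .
\end{align}
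If $A(f,t_0)\leq a$, then by Lemma \ref{lem-frame}(a) a fixed neighborhood of $0$ is mapped into a coordinate ball.
The mean value inequality then gives $|f'(0)|_0^2\leq CA(f,t_0)$.
So we can choose $c$ such that \eqref{eq-small} holds at $t_0$ and $cR^{2n}\leq a/2$.

Let $\beta(f)=c|f'(0)|_0^{2n}$, and consider $E=A-\beta$ on $\mathcal S=\{|f'(0)|_0\leq R\}$.
By \eqref{eq-large} it suffices to show $E\geq0$.
Otherwise let $(f,t)$ be given by Lemma \ref{lem-max}.
As $E(f,t)<0$, the vector $p=f'(0)$ satisfies $0<|p|_0<R$.
In particular the variations of order $1$ stay in $\mathcal S$.
Write $f'=\sum_ib_iv_i$ with $b=(b_1,\dots,b_n)$ holomorphic.

For $r<1$ the disc $f_r(z)=f(rz)$ lies in $\mathcal S$, and $B(f_r)\leq B(f)$.
So (i) gives
\begin{align*}
(1-r^{2n})\beta(f)\geq A(f,t)-A(f_r,t)\geq\frac{1-o(1)}\pi\int_{r<|z|<1}|b|^2\geq(1-o(1))(1-r^2)|b(0)|^2
\end{align*}
as $r\to1$, because $H=I$ on $\dd\DD$ and $|b|^2$ is subharmonic.
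Hence $|b(0)|^2\leq n\beta(f)$.

Next, $f_{i,\sigma}'(0)=p+\sigma v_i(0)$, and $|p|_0^2=\sum_ib_i(0)(v_i(0),p)_0$.
By the Cauchy-Schwarz inequality,
\begin{align*}
\Delta_1\beta\geq cn^2|p|_0^{2n-4}\sum_i|(v_i(0),p)_0|^2\geq\frac{n^2\beta(f)}{|b(0)|^2}\geq n .
\end{align*}
Thus $(\dd_t-\Delta_1)E=-n+\Delta_1\beta\geq0$, contrary to (ii).
This proves \eqref{eq-small}.

\medskip
{\bf Step 3. Boundary values.}
Write $\langle\cdot\rangle$ for the mean over $\dd\DD$.
We claim that
\begin{align}\label{eq-bdry}
\big\langle d_0(f,f(0))\big\rangle\leq CA(f,t)^{1/(2n)}\qquad\text{for all }f\in\mathcal D .
\end{align}
Since $M$ is compact, we may assume $A(f,t)<cR^{2n}$.
Apply \eqref{eq-small} to the restriction of $f$ to the disc $\DD_z$ with center $z$ and radius $(1-|z|)/2$.
This gives
\begin{align}\label{eq-local}
\big((1-|z|)|f'(z)|_0\big)^{2n}\leq C\int_{\DD_z}|f'|^2_{g(t)} .
\end{align}
Multiply by $(1-|z|)^{-2}$ and integrate.
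By Fubini's theorem, $\int_\DD(1-|z|)^{2n-2}|f'|_0^{2n}\leq CA$.
Since $(1-|z|)^{-(2n-2)/(2n-1)}$ is integrable, H\"older's inequality gives $\int_\DD|f'|_0\leq CA^{1/(2n)}$.
Now \eqref{eq-bdry} follows by integrating along radii, using \eqref{eq-local} where $|z|\leq1/2$.

\medskip
{\bf Step 4. The heat equation.}
Let $w$ be a smooth function on $M$ with $|w|\leq1$, and let $t_2\in[t_0,t_\infty)$.
Solve $\Box W=0$ on $[t_2,t_\infty)$ with $W(t_2)=w$, so that $|W|\leq1$.
We claim that, for $t_2$ close to $t_\infty$,
\begin{align}\label{eq-heat}
|W-w|\leq C(w)\,(t_\infty-t_2)^{1/(2n)} .
\end{align}
Fix $x\in M$ and $0<\eta\leq a/2$.
On $\mathcal S=\{f(0)=x\}$ consider
\begin{align*}
E=A+\eta\big(\langle W(f,t)\rangle-w(x)\big)+C_1\eta^{2n/(2n-1)}+n(t-t_2).
\end{align*}
By \eqref{eq-bdry} and Young's inequality, $E\geq0$ at time $t_2$ if $C_1=C_1(w)$ is large.
Where $E<0$ we have $A\leq2\eta\leq a$.
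Because the frame $zv_i$ is unitary on $\dd\DD$, we have $\Delta_1\langle W\circ f\rangle=\langle(\Delta W)\circ f\rangle$.
Hence $(\dd_t-\Delta_1)E=0$, and Lemma \ref{lem-max} gives $E\geq0$.
For the constant disc this says
\begin{align*}
W(x,t)-w(x)\geq-C_1\eta^{1/(2n-1)}-n(t_\infty-t_2)/\eta .
\end{align*}
Take $\eta=(t_\infty-t_2)^{(2n-1)/(2n)}$ and repeat the argument for $-w$.
This proves \eqref{eq-heat}.

\medskip
{\bf Step 5. Conclusion.}
Now let $w$ be a smooth embedding of $M$ into the unit ball of a Euclidean space, and define $W$ componentwise.
With $u=\tr_gg(0)$, we have $|\dd w|_g^2\geq c_1u$ and $|\Delta w|\leq Cu$.
The bounded function $\psi=|W|^2+|W-w|^2$ satisfies
\begin{align*}
\Box\psi=-2|\dd W|_g^2-2|\dd(W-w)|_g^2+2(W-w)\cdot\Delta w\leq-|\dd w|_g^2+C|W-w|u .
\end{align*}
By \eqref{eq-heat}, $\Box\psi\leq-c_1u/2$ if $t_2$ is close to $t_\infty$.
Together with \eqref{eq-Schwarz} this gives $\Box(\log\tr_GG(0)+C\psi)\leq0$ for large $C$.
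So $\tr_GG(0)$ is bounded.
As $\det G$ is constant, $G(t)$ is uniformly equivalent to $G(0)$, and the flow extends by Theorem \ref{thm-G}.
\qed

\section{Solutions in the Same Aeppli Class}\label{sec-class}
We work in the setting of Theorem \ref{thm-class}.
Since $\omega_0(t)$ exists for all time, \eqref{eq-curve} shows that the hypothesis of Proposition \ref{prop-exist} holds.
Write $g_1(0)=g_0(0)+D\xi^0$.
For $s\in[0,1]$, let $g_s(t)$ be the solution starting at $g_0(0)+sD\xi^0$.
It exists for all $t\geq0$ and is smooth in $(s,t)$.

Let $\xi_s(t)$ solve \eqref{eq-xi} along $g_s(t)$ with initial value $\xi^0$.
By Lemma \ref{lem-lin}, uniqueness for the linearized system, and Theorem \ref{thm-Bochner},
\begin{align}\label{eq-var}
\dd_sg_s(t)=D\xi_s(t),\qquad |\xi_s(t)|_{g_s(t)}\leq\ell:=\max_{s'}\max_M|\xi^0|_{g_{s'}(0)} .
\end{align}
We abbreviate $N(s,t)=N(\omega_s(t))$.

\subsection{An observation on the curvature scale}
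\begin{prop}\label{prop-scale}
There is $\Lambda=\Lambda(n,\ell)>0$ with the following property.
Let $\varrho:[t_1,\infty)\to[0,\infty)$ satisfy $\varrho(t_1)=0$ and $|\varrho(t)-\varrho(t')|\leq|t-t'|^{1/2}$.
If $\varrho(t)^2N(s_1,t)<1$ for all $t\geq t_1$, then
\begin{align*}
\big(\varrho(t)-\Lambda(s-s_1)\big)_+^2\,N(s,t)<1\qquad\text{for all }s\in[s_1,1],\ t\geq t_1 .
\end{align*}
\end{prop}
\begin{proof}
Put $r(s,t)=(\varrho(t)-\Lambda(s-s_1))_+$ and $\nu=|\Omega|^2+|\n T|^2+|T|^4$.
Fix $t_2>t_1$.
The function $r^4\nu$ is continuous on the compact set $M\times[s_1,1]\times[t_1,t_2]$, and is less than $1$ for $s=s_1$.
Suppose it reaches $1$.
Let $s$ be the least parameter at which it does so, say at $(x,t)$, and write $r=r(s,t)>0$.
At this point
\begin{align}\label{eq-touch}
\dd_s\nu\geq\dd_s(r^{-4})=4\Lambda r^{-5}.
\end{align}

On the other hand $r^2\leq t-t_1$, and $r(s,t')\geq r/2$ for $t'\in[t-r^2/4,t]$.
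So $N(s,\cdot)\leq4r^{-2}$ on this interval.
By \eqref{eq-var} and Lemma \ref{lem-der}, $h=\dd_sg$ satisfies $|\n^mh|\leq C\ell r^{-m-1}$ at time $t$, for $m\leq2$.
The variation of the Chern connection is $g^{-1}\n'h$.
Hence, writing $*$ for metric contractions,
\begin{gather*}
\dd_sT=\n h+h*T,\qquad \dd_s\Omega=\n^2h+h*\Omega,\\
\dd_s\n T=\n^2h+\n h*T+h*\n T .
\end{gather*}
Thus $|\dd_s\nu|\leq C(n)\ell r^{-5}$.
This contradicts \eqref{eq-touch} if $4\Lambda>C(n)\ell$.
\end{proof}

The constant $\Lambda$ does not depend on the geometry of $g_s(t)$ before time $t_1$, about which we know nothing quantitative.

\subsection{Proof of Theorem \ref{thm-class}}
We use the following standard fact.
If a path of metrics satisfies $|\n^m\dd_sg_s|_{g_s}\leq\epsilon_m(s)$ with each $\int\epsilon_m\,ds$ bounded, then the metrics are uniformly equivalent and define equivalent $C^m$ norms.
Moreover, the $C^m$ norm of the difference of two of them is at most $C\sum_{l\leq m}\int\epsilon_l\,ds$.
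This follows by integrating the variations of the metric and of the connection.

\begin{proof}[Proof of (a)]
Choose $\kappa\in(0,1]$ with $\kappa^2tN(0,t)<1$ for all $t$.
Proposition \ref{prop-scale} with $s_1=t_1=0$ and $\varrho=\kappa\sqrt t$ gives $N(s,t)\leq4/(\kappa^2t)$ for all $s$ and all large $t$.
Then Lemma \ref{lem-der}, with $r=\kappa\sqrt t/2$, gives $|\n^m\dd_sg_s(t)|\leq C_mt^{-(m+1)/2}$.
Apply the fact above to the path $g_s(t)/t$.
\end{proof}

For (b) we need a lemma.
Let $Y_s(t)$ be the real vector field attached to $\xi_s(t)$.

\begin{lemma}\label{lem-gauge}
Suppose $N(s,t)$ is bounded on $[s_1,s_2]\times[0,\infty)$, and the diameter of $g_{s_1}(t)$ is bounded.
Define diffeomorphisms $\Psi_{s,t}$ by
\begin{align*}
\dd_s\Psi_{s,t}=-Y_s(t)\circ\Psi_{s,t},\qquad\Psi_{s_1,t}=\mathrm{id}.
\end{align*}
Then, uniformly in $s\in[s_1,s_2]$ and for every $m$:

(i) the metrics $g_s(t)$ are uniformly equivalent to $g_{s_1}(t)$, and $g_s(t)$ and $Y_s(t)$ are bounded in $C^m(g_{s_1}(t))$;

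(ii) $\Psi_{s,t}^*g_s(t)-g_{s_1}(t)$ and $\Psi_{s,t}^*J-J$ tend to zero in $C^m(g_{s_1}(t))$ as $t\to\infty$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem-der}, all covariant derivatives of $\xi_s$ and $\dd_sg_s$ are bounded.
This gives (i).
In particular each $g_s(t)$ has bounded diameter, so Proposition \ref{prop-decay} applies for each $s$.
Now
\begin{align*}
\dd_s(\Psi_{s,t}^*g_s)=\Psi_{s,t}^*(D\xi_s-\Lie_{Y_s}g_s),\qquad
\dd_s(\Psi_{s,t}^*J)=-\Psi_{s,t}^*\Lie_{Y_s}J .
\end{align*}
Measure the right hand sides in $C^m(\Psi_{s,t}^*g_s)$.
By Lemma \ref{lem-Lie} their norms are uniformly bounded, and tend to zero as $t\to\infty$ for each $s$.
By dominated convergence the integrals of these norms over $[s_1,s_2]$ tend to zero.
This gives (ii).
\end{proof}

\begin{proof}[Proof of (b)]
Choose $r_0>0$ with $\limsup_{t\to\infty}N(0,t)<r_0^{-2}$.
Call $s$ \emph{good} if $\limsup_{t\to\infty}N(s,t)<r_0^{-2}$ and $g_s(t)$ has bounded diameter.
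Then $0$ is good.

Suppose $s_1$ is good, and take $t_1$ with $N(s_1,t)<r_0^{-2}$ for $t\geq t_1$.
Put $s_2=\min(1,s_1+r_0/(2\Lambda))$.
Proposition \ref{prop-scale} with $\varrho=\min(r_0,\sqrt{t-t_1})$ gives
\begin{align*}
N(s,t)\leq4r_0^{-2}\qquad\text{for }s\in[s_1,s_2],\ t\geq t_1+r_0^2 .
\end{align*}
For earlier times $N$ is bounded by compactness.
So Lemma \ref{lem-gauge} applies on $[s_1,s_2]$.
The quantity $N$ is a diffeomorphism invariant of the pair $(g,J)$, so (ii) implies $N(s,t)-N(s_1,t)\to0$.
Hence every $s\in[s_1,s_2]$ is good.

The step $r_0/(2\Lambda)$ does not depend on $s_1$.
After finitely many steps we find that $N$ is bounded on $[0,1]\times[0,\infty)$.
Now apply Lemma \ref{lem-gauge} on $[0,1]$, and take $\Psi_t=\Psi_{1,t}$.
\end{proof}

\section{Steady Solitons and Bismut Einstein Metrics}\label{sec-soliton}

\subsection{Proof of Theorem \ref{thm-main}}
\begin{proof}[Proof of (a)]
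Apply Section \ref{sec-class} to $\omega_0(t)=\Theta_t^*\hat\omega$ and $\omega_1(t)=\omega(t)$.
The hypothesis of Theorem \ref{thm-class}(b) holds, so Lemma \ref{lem-gauge} holds on $[0,1]$.
Put
\begin{align*}
\tilde g(t)=(\Theta_t^{-1})^*g(t),\qquad\tilde\Psi_{s,t}=\Theta_t\circ\Psi_{s,t}\circ\Theta_t^{-1}.
\end{align*}
By (i), $\tilde g(t)$ is uniformly equivalent to $\hat g$ and bounded in $C^\infty$.
Also the paths $s\mapsto\tilde\Psi_{s,t}$ are generated by vector fields which are bounded in $C^\infty$.
So any sequence $t_j\to\infty$ has a subsequence along which $\tilde\Psi_{s,t_j}$ converges smoothly, uniformly in $s$, to a continuous path of diffeomorphisms $\tilde\Psi_s$ with $\tilde\Psi_0=\mathrm{id}$.
By (ii), each $\tilde\Psi_s$ is holomorphic, and $\tilde\Psi_{1,t_j}^*\tilde g(t_j)\to\hat g$.
Thus $\Phi=\tilde\Psi_1^{-1}$ lies in $\Aut^0(M)$, and $\tilde g(t_j)\to\Phi^*\hat g$.
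\end{proof}

\begin{proof}[Proof of (b)]
If $\omega$ is a steady soliton, then $\omega(t)$ is a pullback of $\omega$ by an element of $\Aut^0(M)$.
So by (a) there are $\Phi_j\in\Aut^0(M)$ with $\Phi_j^*\omega\to\hat\omega$.
The maps $\Phi_j$ and their inverses are uniformly Lipschitz.
A subsequence therefore converges to some $\Phi_\infty\in\Aut^0(M)$, and $\Phi_\infty^*\omega=\hat\omega$.
\end{proof}

\begin{proof}[Proof of (c)]
Here we take $\Theta_t=\mathrm{id}$.
The flow preserves the Aeppli class, since by \eqref{eq-flow} the class of $\rho^{1,1}$ is the same for all metrics, and it vanishes for $\hat\omega$.
Replacing $\hat\omega$ by a limit point given by (a), we may assume that $\omega(t_j)\to\hat\omega$ for some $t_j\to\infty$.

Let $\mathcal V$ be the closure in $C^{2,\alpha}$ of the forms $D\xi$.
Let $\mathcal G\subset\Aut^0(M)$ be the stabilizer of the Aeppli class.
It is a closed subgroup, whose Lie algebra consists of the real holomorphic fields $Y$ with $\Lie_Y\hat\omega\in\mathcal V$.
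The pullbacks of $\hat\omega$ by a small neighborhood of the identity in $\mathcal G$ form a finite dimensional submanifold $\mathcal O\subset\hat\omega+\mathcal V$ of fixed points.
Let $\mathcal T$ be its tangent space at $\hat\omega$.

By Schauder theory, the time $k$ map $P_k$ of the flow is defined and $C^1$ near $\hat\omega$ in $\hat\omega+\mathcal V$.
Its derivative at $\hat\omega$ is $L^k$, where $L$ is the time one map of the linearized flow.
The operator $L$ is smoothing, hence compact, and it is the identity on $\mathcal T$.

Let $h\in\mathcal V$.
Then $Lh=D\xi(0)$ for some smooth $\xi(0)$.
By Lemma \ref{lem-lin}, $L^{k+1}h=D\xi(k)$, where $\xi$ solves \eqref{eq-xi} along the constant solution $\hat\omega$.
The forms $\xi(k)$ are bounded in $C^\infty$ by Lemma \ref{lem-der}.
By Proposition \ref{prop-decay} and Lemma \ref{lem-Lie}, every limit point of $D\xi(k)$ lies in $\mathcal T$.
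So the powers of $L$ tend to zero strongly on $\mathcal V/\mathcal T$.
By compactness they tend to zero in norm.
Fix $k$ such that $L^k$ has norm less than $1/4$ on $\mathcal V/\mathcal T$.

Let $\omega'\in\hat\omega+\mathcal V$ be close to $\hat\omega$.
Write $\omega'=\omega''+h$, with $\omega''\in\mathcal O$ and $\|h\|=d(\omega',\mathcal O)$.
Then
\begin{align*}
P_k(\omega')=\omega''+h_1+h_2+o(\|h\|),\qquad h_1\in\mathcal T,\quad\|h_1\|\leq C\|h\|,\quad\|h_2\|\leq\tfrac14\|h\|,
\end{align*}
and $\omega''+h_1$ is within $o(\|h\|)$ of $\mathcal O$.
Hence, near $\hat\omega$,
\begin{align*}
d(P_k(\omega'),\mathcal O)\leq\tfrac12d(\omega',\mathcal O),\qquad
\sup_{t\leq k}\|P_t(\omega')-\omega'\|\leq Cd(\omega',\mathcal O).
\end{align*}
Start at $\omega(t_j)$ with $j$ large and iterate.
The flow then stays near $\hat\omega$, and converges exponentially in $C^{2,\alpha}$ to a point of $\mathcal O$.
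Interpolation with the bounds in (a) gives exponential convergence in every $C^m$.
\end{proof}

\subsection{Proof of Corollary \ref{cor-main}}
\begin{proof}
(a) If $\lambda=0$, apply Theorem \ref{thm-main}(b).
If $\lambda\neq0$, both metrics are K\"ahler Einstein by \cite{Ye}.
The claim then follows from the maximum principle for $\lambda<0$, and from the theorem of Bando and Mabuchi \cite{BM} for $\lambda>0$.

(b) Averaging $\hat\omega$ over the group gives an invariant pluriclosed metric in the same class.
The flow starting there remains invariant.
By Theorem \ref{thm-main}(c) its limit is an invariant metric of the form $\Phi^*\hat\omega$.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{lem-lin}}
\begin{proof}
The tensor $h=D\xi$ is pluriclosed, so we may linearize the first expression in \eqref{eq-flow}.
Let $\chi=g^{\bar ji}\n_{\bar j}\xi_i$.
Then $\tr_gh=2\re\chi$, so that $\dd_k\dd_{\bar l}\tr_gh=(D\dd\chi)_{k\bar l}$.
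The linearization is therefore $D(\dd\chi+\delta\tau)$, where $\delta\tau$ is the variation of $\tau$.
We have
\begin{align*}
\dd_ih_{k\bar j}-\dd_kh_{i\bar j}=\dd_i\dd_{\bar j}\xi_k-\dd_k\dd_{\bar j}\xi_i
=\n_i\n_{\bar j}\xi_k-\n_k\n_{\bar j}\xi_i+T_{ik}^p\n_{\bar j}\xi_p .
\end{align*}
Take the trace, and add the term coming from the variation of $g^{-1}$.
In a unitary frame,
\begin{align*}
\delta\tau_k=\Delta\xi_k-\dd_k\chi+\sum_{i,j}T_{ik\bar j}\big(\n_{\bar i}\xi_j-h_{j\bar i}\big).
\end{align*}
Since $h_{j\bar i}=\n_{\bar i}\xi_j+\overline{\n_{\bar j}\xi_i}$, the form $\dd\chi+\delta\tau$ is the right hand side of \eqref{eq-xi}.
As $D$ does not depend on the metric, the lemma follows.
\end{proof}

\subsection{Proof of Lemma \ref{lem-frame}}
\begin{proof}
(a) Otherwise Brody's reparametrization \cite{Bro} produces a non-constant holomorphic map $\mathbb C\to M$ of area at most $a$ for some $g(t)$, $t\leq t_1$.
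Its graph has finite area in $\mathbb P^1\times M$.
By Bishop's theorem \cite{Bis} the map extends to $\mathbb P^1$, contradicting \eqref{eq-gap}.

(b) Assume first that $f$ is holomorphic near $\overline\DD$.
Choose any holomorphic frame.
Its Gram matrix on $\dd\DD$ is a smooth positive loop.
So it factors as $bb^*$, with $b:\overline\DD\to GL_n(\mathbb C)$ smooth and holomorphic in $\DD$ \cite[Theorem 8.1.1]{PS}.
Changing the frame by $b^{-1}$, we obtain $H=I$ on $\dd\DD$.

The curvature of $f^*T^{1,0}M$ is bounded by $C|f'|^2$.
Hence $\dd_z\dd_{\bar z}\log|v_i|^2\geq-C|f'|^2$, and
\begin{align*}
\log|v_i(z)|^2\leq C\int_\DD\log\Big|\frac{1-\bar\zeta z}{z-\zeta}\Big|\,|f'(\zeta)|^2\leq C .
\end{align*}
For the last inequality, use (a) where $|\zeta-z|<(1-|z|)/2$; elsewhere the kernel is bounded and we use $A\leq a$.
The same estimate holds for the dual frame, so $C^{-1}I\leq H\leq CI$.

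The connection matrix $\Gamma=(\dd_zH)H^{-1}$ now satisfies $|\dd_{\bar z}\Gamma|\leq C|f'|^2$.
Since $H$ is constant on $\dd\DD$, the matrix $z\Gamma$ is Hermitian there.
With $V=\dd_{\bar z}\Gamma$, put
\begin{align*}
\Gamma_0(z)=\frac1\pi\int_\DD\Big(\frac{V(\zeta)}{z-\zeta}+\frac{\bar\zeta\,V(\zeta)^*}{1-\bar\zeta z}\Big).
\end{align*}
On $\dd\DD$ the matrix $z\Gamma_0+\frac1\pi\int_\DD V^*$ is Hermitian.
So $z(\Gamma-\Gamma_0)$ is holomorphic, and has constant anti-Hermitian part on $\dd\DD$.
It is therefore constant, and it vanishes at $0$.
Thus $\Gamma=\Gamma_0$.
As $|1-\bar\zeta z|\geq|z-\zeta|$, the Hardy-Littlewood-Sobolev and H\"older inequalities give
\begin{align*}
\|\Gamma\|_{L^4}\leq C\||f'|^2\|_{L^{4/3}}\leq C\|f'\|_{L^2}\|f'\|_{L^4}\leq CB(f)^{1/4}.
\end{align*}

For a general $f$, apply this to $f(rz)$, for which $A$ and $B$ are no larger.
As $r\to1$, a subsequence of the frames converges uniformly and weakly in $W^{1,4}$.
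The limit is the required frame.
\end{proof}

\subsection{Proof of Lemma \ref{lem-area}}
\begin{proof}
Fix $i$, and let $\gamma$ be the pullback of $g(t)$ by $(z,\sigma)\mapsto f_{i,\sigma}(z)$.
The pluriclosed condition gives
\begin{align*}
\dd_\sigma\dd_{\bar\sigma}\gamma_{z\bar z}
=\dd_z\dd_{\bar z}\gamma_{\sigma\bar\sigma}
+2\re\dd_{\bar z}\big(\dd_\sigma\gamma_{z\bar\sigma}-\dd_z\gamma_{\sigma\bar\sigma}\big).
\end{align*}
At $\sigma=0$ we have $\gamma_{\sigma\bar\sigma}=|z|^{2k}H_{i\bar i}$, and the last bracket equals $|z|^{2k}T(v_i,f',\bar v_i)$.
On the other hand, pulling back \eqref{eq-flow} by $f$ gives
\begin{align*}
\dd_t|f'|^2=\dd_z\dd_{\bar z}\log\det H+2\re\dd_{\bar z}\sum_{i,j}H^{\bar ji}T(v_i,f',\bar v_j).
\end{align*}
Sum the first identity over $i$ and subtract the second.
We obtain
\begin{align}\label{eq-density}
\sum_i\dd_\sigma\dd_{\bar\sigma}|f_{i,\sigma}'|^2\Big|_{\sigma=0}-\dd_t|f'|^2
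=n\,\dd_z\dd_{\bar z}|z|^{2k}+\dd_z\dd_{\bar z}q_1+2\re\dd_{\bar z}q_2,
\end{align}
where
\begin{align*}
q_1=|z|^{2k}(\tr H-n)-\log\det H,\qquad
q_2=\sum_{i,j}\big(|z|^{2k}\delta_{ij}-H^{\bar ji}\big)T(v_i,f',\bar v_j).
\end{align*}
With $\epsilon(z)=|H-I|+(1-|z|)$, we have
\begin{align*}
|\dd_zq_1|+|q_2|\leq C\epsilon(z)\big(1+|\dd_zH|+|f'|\big).
\end{align*}
Since $H-I\in W_0^{1,2}$, Hardy's inequality shows that $\epsilon(z)/(1-|z|)$ is in $L^2$.
So $(|\dd_zq_1|+|q_2|)/(1-|z|)$ is integrable.

Multiply \eqref{eq-density} by a cutoff function which vanishes within distance $\delta$ of $\dd\DD$, equals $1$ beyond distance $2\delta$, and has gradient at most $C/\delta$.
After integration by parts, the terms with $q_1$ and $q_2$ tend to zero as $\delta\to0$.
The left hand side is integrable, and $\int_\DD\dd_z\dd_{\bar z}|z|^{2k}=\pi k$.
This proves $\Delta_kA-\dd_tA=nk$.

For $B$, use the Chern connection $\n^0$ of $g(0)$, with torsion $T^0$.
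The section $f'_{i,\sigma}$ is holomorphic in $\sigma$, and its covariant derivative at $\sigma=0$ is $\n^0_z(z^kv_i)+T^0(z^kv_i,f')$.
Hence
\begin{align*}
\dd_\sigma\dd_{\bar\sigma}|f_{i,\sigma}'|_0^4\Big|_{\sigma=0}\leq C|f'|_0^2\big(1+|f'|_0^2+|\n v_i|^2\big).
\end{align*}
Integrating and applying Lemma \ref{lem-frame}(b), we get $\Delta_kB\leq C(1+B)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALL} V. Apostolov, A. Lahdili and K.-H. Lee, \emph{Pluriclosed 3-folds with vanishing Bismut Ricci form: general theory in the quasi-regular case}, arXiv:2601.04937.

\bibitem{ASU} V. Apostolov, J. Streets and Y. Ustinovskiy, \emph{Variational structure and uniqueness of generalized K\"ahler-Ricci solitons}, Peking Math. J. 6 (2023).

\bibitem{BM} S. Bando and T. Mabuchi, \emph{Uniqueness of Einstein K\"ahler metrics modulo connected group actions}, Adv. Stud. Pure Math. 10 (1987), 11--40.

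\bibitem{Bar} G. Barbaro, \emph{Bismut Hermitian Einstein metrics and the stability of the pluriclosed flow}, arXiv:2307.10207.

\bibitem{Bis} E. Bishop, \emph{Conditions for the analyticity of certain sets}, Michigan Math. J. 11 (1964), 289--304.

\bibitem{Bro} R. Brody, \emph{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. 235 (1978), 213--219.

\bibitem{Cal} E. Calabi, \emph{On K\"ahler manifolds with vanishing canonical class}, in Algebraic Geometry and Topology, Princeton Univ. Press, 1957, 78--89.

\bibitem{Cao} H.-D. Cao, \emph{Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds}, Invent. Math. 81 (1985), 359--372.

\bibitem{DGX} Y.-H. Du, B. Guo and S.-Y. Xie, \emph{Analytic construction of rational curves on Fano manifolds}, arXiv:2609.11612.

\bibitem{For} F. Forstneri\v{c}, \emph{Manifolds of holomorphic mappings from strongly pseudoconvex domains}, Asian J. Math. 11 (2007), 113--126.

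\bibitem{GJS} M. Garcia-Fernandez, J. Jordan and J. Streets, \emph{Non-K\"ahler Calabi-Yau geometry and pluriclosed flow}, J. Math. Pures Appl. 177 (2023), 329--367.

\bibitem{JS} J. Jordan and J. Streets, \emph{On a Calabi-type estimate for pluriclosed flow}, Adv. Math. 366 (2020); arXiv:1909.00808.

\bibitem{Lee} K.-H. Lee, \emph{Dynamical stability of pluriclosed and generalized Ricci solitons}, arXiv:2504.12525.

\bibitem{OAI} OpenAI, \emph{Canonical ampleness of compact hyperbolic K\"ahler manifolds}, preprint, 2026, github.com/openai/math.

\bibitem{PR} F. Podest\`a and A. Raffero, \emph{New inhomogeneous Bismut Hermitian-Einstein threefolds with large symmetry group}, arXiv:2610.37102.

\bibitem{PS} A. Pressley and G. Segal, \emph{Loop Groups}, Oxford Univ. Press, 1986.

\bibitem{QT} X. Qin and Y. Tian, \emph{Chern holomorphic sectional curvature: canonical ampleness, rigidity, and flatness counterexamples}, arXiv:2609.25762.

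\bibitem{Sch} M. Schweitzer, \emph{Autour de la cohomologie de Bott-Chern}, arXiv:0709.3528.

\bibitem{St19} J. Streets, \emph{Classification of solitons for pluriclosed flow on complex surfaces}, Math. Ann. 375 (2019), 1555--1595.

\bibitem{St26} J. Streets, \emph{Pluriclosed flow on K\"ahler manifolds}, arXiv:2611.11614.

\bibitem{ST10} J. Streets and G. Tian, \emph{A parabolic flow of pluriclosed metrics}, Int. Math. Res. Not. (2010), 3101--3133.

\bibitem{ST11} J. Streets and G. Tian, \emph{Hermitian curvature flow}, J. Eur. Math. Soc. 13 (2011), 601--634.

\bibitem{TZ} G. Tian and X. Zhu, \emph{Convergence of the K\"ahler-Ricci flow on Fano manifolds}, J. Reine Angew. Math. 678 (2013), 223--245.

\bibitem{WZ} H. Wondo and Z. Zhang, \emph{Independence of singularity type for numerically effective K\"ahler-Ricci flows}, Geom. Topol. 29 (2025).

\bibitem{Ye} Y. Ye, \emph{Bismut Einstein metrics on compact complex manifolds}, arXiv:2212.04060.

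\bibitem{ZZ} J. Zhang and K. Zhou, \emph{On compact steady pluriclosed soliton surfaces}, arXiv:2608.30638.

\end{thebibliography}

\end{document}
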